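\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\COV}{\mathrm{COV}}
\newcommand{\Qu}{\mathrm{Q}}
\newcommand{\Maj}{\mathrm{Maj}}
\newcommand{\curl}{\mathrm{curl}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Noise sensitivity of the critical Ising model via damage estimates}
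\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sample the critical planar Ising model with the heat-bath dynamics, and resample an arbitrarily small proportion of the random numbers that were used. We prove that the Benjamini--Kalai--Schramm theorem holds for this noise, in spite of the long-range correlations. It follows that crossing events, the magnetization field and even the majority function are noise sensitive. In every dimension, we show that the theorem holds if and only if the expected damage caused by one spin flip tends to zero, and that this is the case whenever the infrared bound is not saturated. We also prove that crossings of critical FK percolation with $1<q<2$ are sensitive to the same noise.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Noise sensitivity of the critical Ising model}\label{ssec:noise}

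Let $d\ge2$ and $\beta\le\beta_c$, and let $\mu$ be the Gibbs measure of the nearest-neighbour Ising model on $\Z^d$ without external field. This measure is unique (see \cite{FV17,ADS15}). Given that the other spins agree with $\eta\in\{-1,+1\}^{\Z^d}$, the spin at $x$ equals $+1$ with probability
\[
p_x(\eta)=\tfrac12\Big(1+\tanh\big(\beta\textstyle\sum_{y\sim x}\eta_y\big)\Big).
\]
There is a standard way of producing $\mu$ from independent random variables. Each site carries a Poisson clock of rate $1$ on $\R$, and each ring carries a \emph{label} $U$, uniform in $[0,1]$. When the clock at $x$ rings, the spin at $x$ becomes $+1$ if $U\le p_x$, and $-1$ otherwise. These updates preserve the order between configurations. Since $\mu$ is unique, the configuration at time $0$ of the dynamics started at time $-t$ converges almost surely as $t\to\infty$, and the limit does not depend on the initial condition \cite{PW96,vdBS99}. We denote this limit by $\sigma$. It has law $\mu$.

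Let $\eps\in(0,1]$. Keep the clocks, resample each label independently with probability $\eps$, and let $\sigma^\eps$ be the configuration produced by the new labels. For a function $f$ of the spins, we set
\[
\Qu_\eps(f)=\E[f(\sigma)f(\sigma^\eps)],\qquad \COV_\eps(f)=\Qu_\eps(f)-\mu(f)^2 .
\]
A sequence $(f_n)$ is \emph{noise sensitive} if $\COV_\eps(f_n)\to0$ for every $\eps\in(0,1]$. When $\beta=0$, each spin is determined by its last label, and we recover the notion of Benjamini, Kalai and Schramm \cite{BKS99}. For every $\beta\le\beta_c$ the noise changes few spins: $\sigma_0$ is a measurable function of the clocks and labels, so $\Pro[\sigma_0\ne\sigma_0^\eps]\to0$ as $\eps\to0$.

\medskip

Write $\nabla_xf(\eta)=f(\eta^{x,+})-f(\eta^{x,-})$, where $\eta^{x,\pm}$ is $\eta$ with the spin at $x$ set to $\pm1$, and let
\[
H(f)=\sum_x\mu(|\nabla_xf|)^2 .
\]
For the indicator of an event, $H(f)$ is the sum of the squared probabilities of being pivotal. The fundamental theorem of \cite{BKS99} states that, for independent uniform bits, $H(f_n)\to0$ implies noise sensitivity, with a converse for increasing functions. Its first application was to crossings in critical planar percolation. That application was made quantitative in \cite{SS10} and sharp in \cite{GPS10}.

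Tassion and Vanneuville \cite{TV23} gave a non-spectral proof of the sharp result, with the aim of reaching dependent models. They later treated Ising crossings at $\beta<\beta_c$ \cite{TV25}, the noise being the Glauber dynamics run for a short time. As they observe, crossings are not sensitive to that noise at $\beta_c$. The same is true of the magnetization, because of critical slowing down. Our main result is that, for the noise on the labels, the whole theorem of \cite{BKS99} holds at the critical point. A function is \emph{local} if it depends on finitely many spins.

\begin{theorem}[Noise sensitivity at $\beta_c$]\label{thm:BKS}
Let $d=2$ and $\beta=\beta_c$. For every sequence $(f_n)$ of local functions with bounded variances,
\[
\lim_{n\to\infty}H(f_n)=0\quad\Longrightarrow\quad (f_n)\text{ is noise sensitive}.
\]
If the functions $f_n$ are increasing, the converse also holds.
\end{theorem}

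Let $\Lambda_n=\{-n,\dots,n\}^d$ and $M_n=\sum_{x\in\Lambda_n}\sigma_x$. Let $\Maj_n=\one_{M_n>0}$ be the majority function. In the plane, let $g_n$ be the indicator of the event that a nearest-neighbour path of $+$ spins crosses $\Lambda_n$ from left to right.

\begin{corollary}\label{cor:ex}
For $d=2$ and $\beta=\beta_c$, both $(g_n)$ and $(\Maj_n)$ are noise sensitive.
\end{corollary}

For independent bits, majority is the basic example of a noise \emph{stable} function. At $\beta_c$, two configurations that agree on $99\%$ of the sites have asymptotically independent majorities. This reflects a general fact: the more slowly an observable evolves in time, the more sensitive it is to the labels. To state it, let
\[
\cE(f)=\sum_x\mu\big(p_x(1-p_x)(\nabla_xf)^2\big)
\]
be the Dirichlet form of the dynamics.

\begin{theorem}[Slow observables are sensitive]\label{thm:slow}
Let $d=2$ and $\beta=\beta_c$. There exist $c\in(0,1)$ and $C>0$ such that, for every $\eps\in(0,1]$ and every non-constant local function $f$,
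\[
0\le\frac{\COV_\eps(f)}{\Var(f)}\le C\left(\frac{\cE(f)}{\Var(f)}\right)^{c\eps}.
\]
In particular, the correlation between $M_n(\sigma)$ and $M_n(\sigma^\eps)$ is at most $Cn^{-c\eps}$.
\end{theorem}

By \cite{CGN15}, the field $\Phi_n(\sigma)=n^{-15/8}\sum_x\sigma_x\delta_{x/n}$ converges in law to the continuum magnetization field.

\begin{corollary}\label{cor:field}
Let $d=2$ and $\beta=\beta_c$, and assume that $\eps_n\log n\to\infty$. Then the pair $(\Phi_n(\sigma),\Phi_n(\sigma^{\eps_n}))$, tested against finitely many smooth compactly supported functions, converges in law to two independent copies of the magnetization field.
\end{corollary}

\subsection{Damage and higher dimensions}\label{ssec:damage}

Sample $\eta$ according to $\mu$, and run two copies of the dynamics from $\eta^{0,+}$ and $\eta^{0,-}$ with the same clocks and labels. The \emph{damage} $D(t)$ is the expected number of sites where the copies differ at time $t$. Its integral over $t\ge 0$ is comparable to the susceptibility, hence infinite at $\beta_c$. The next theorem shows that the question is whether $D(t)$ nevertheless tends to $0$. Let
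\[
\chi(n)=\sum_{x\in\Lambda_n}\mu(\sigma_0\sigma_x).
\]

\begin{theorem}[A criterion in every dimension]\label{thm:crit}
Let $d\ge2$ and $\beta=\beta_c$. The following are equivalent:
\begin{itemize}
\item[(1)] every sequence of local functions with bounded variances and $H(f_n)\to0$ is noise sensitive;
\item[(2)] the sequence $M_n/\sqrt{\Var(M_n)}$ is noise sensitive;
\item[(3)] $D(t)\to0$ as $t\to\infty$.
\end{itemize}
Moreover, all three hold if
\begin{equation}\label{eq:anom}
\liminf_{n\to\infty}\ \chi(n)/n^2=0 .
\end{equation}
\end{theorem}

We will use three classical facts about the critical two-point function. First, $\chi(n)\to\infty$ \cite{Sim80}. Second, $\chi(n)\le Cn^2$, which for $d\ge3$ is the infrared bound \cite{FSS76,ADS15}. Third, in the plane \cite{MW73},
\begin{equation}\label{eq:wu}
\mu(\sigma_0\sigma_x)\asymp(1+|x|)^{-1/4},\quad\text{hence}\quad\chi(n)\asymp n^{7/4}\quad\text{and}\quad\Var(M_n)\asymp n^{15/4}.
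\end{equation}

\begin{remark}
Condition \eqref{eq:anom} is a weak form of the positivity of the anomalous dimension. For $d=3$ it has long been predicted, and proofs have been announced in recent preprints (see the bibliography of \cite{Sca26}). We have not checked them, so in this dimension we keep \eqref{eq:anom} as a hypothesis. For $d\ge5$ we expect all three properties to fail.
\end{remark}

\subsection{FK percolation}\label{ssec:FK}

The same noise can be defined for critical FK percolation on $\Z^2$ with cluster weight $q\in[1,4]$, by means of its heat-bath dynamics (see Section~\ref{sec:FK}). For $q=1$ it is the usual noise on Bernoulli percolation.

\begin{theorem}\label{thm:FK}
Let $1<q<2$. For critical FK percolation on $\Z^2$, the left-right crossings of $\Lambda_n$ are noise sensitive.
\end{theorem}

The proof uses two static estimates from the preprint \cite{Pei26}, which are stated in Section~\ref{sec:FK}. The results on the Ising model do not depend on them.

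\begin{remark}[What is not proved]
Our bounds need $\eps\gg1/\log n$. We do not obtain a sharp threshold as in \cite{GPS10,TV23}; for the planar magnetization, the natural guess is $n^{-15/8}$. Also, Theorem~\ref{thm:FK} concerns the noise on the labels. It does not say that FK crossings decorrelate after a short time of the dynamics, which is the form of the question raised in \cite{TV23}.
\end{remark}

\subsection{Organization of the paper}

Section~\ref{sec:sketch} explains the strategy and the origin of the tools. Section~\ref{sec:diff} reduces noise sensitivity to an estimate on $H$ along the dynamics. Section~\ref{sec:kato} contains the inequality that allows us to treat non-monotone functions, and Section~\ref{sec:decay} proves that the damage decays. Theorems~\ref{thm:BKS}, \ref{thm:slow} and~\ref{thm:crit} are proved in Section~\ref{sec:main}, the corollaries in Section~\ref{sec:app}, and Theorem~\ref{thm:FK} in Section~\ref{sec:FK}.

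\paragraph{Convention for the constants.} The letters $c,C$ denote positive constants whose values may change from line to line. They may depend on $d$, $\beta$ and $q$, but never on $\eps$, on the function under study, or on scales and times. We write $a\asymp b$ when $ca\le b\le Ca$.

\section{Discussion and sketch of proof}\label{sec:sketch}

\subsection{Sketch of proof}

Let $(P_t)$ be the semigroup of the dynamics, and suppose first that $f$ is increasing. A label at position $x$ and time $-t$ has influence of order $\mu(\nabla_xP_tf)$ on $f(\sigma)$. The analogue of the sum of squared influences is therefore
\begin{equation}\label{eq:W}
W(f)=\int_0^\infty H(P_tf)\,dt .
\end{equation}
Differentiating $\Qu_\eps(P_tf)$ in $t$ and using hypercontractivity, we show that, if $\Var(f)\le1$,
\[
c(1-\eps)W(f)\le\COV_\eps(f)\le CW(f)^{c\eps}.
\]

The difficulty is to bound $W(f)$. The total influence of the labels at $x$ is of order $\Cov(f,\sigma_x)$, and this gives $W(f)\le C\sum_x\Cov(f,\sigma_x)^2$. That bound suffices for FK percolation with $q<2$. For the critical Ising model it is useless, since the sum diverges even for $f=\sigma_0$. We have to show that the influence is spread thinly over time, without knowing the dynamical exponent.

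We split the integral \eqref{eq:W} at a large time $T$. The first part is at most $Ce^{CT}H(f)$, because information travels at finite speed. For the second part, reversibility moves the semigroup from $f$ to a linear function of the spins, and this gives
\begin{equation}\label{eq:sketch}
H(P_TF)\le C\,D(T)\,\cE(F).
\end{equation}
Since $\int_0^\infty\cE(P_tf)\,dt=\Var(f)/2$, we obtain
\[
W(f)\le Ce^{CT}H(f)+C\,D(T)\Var(f).
\]
A Kato-type inequality, which follows from the monotonicity of the rates, extends this to functions that are not monotone.

It remains to prove that $D(T)\to0$. The damage at a site $x$, integrated over all times, is of order $\mu(\sigma_0\sigma_x)$. A second differential inequality shows that the damage spreads at most diffusively. So, up to time $T$, it is essentially confined to a box of size $\sqrt T$, and heuristically
\[
T\,D(T)\lesssim\int_0^TD(t)\,dt\lesssim\chi(\sqrt T).
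\]
In the plane, the right-hand side is of order $T^{7/8}$, which is much smaller than $T$.

\subsection{Further connections with other works}

\paragraph{Proofs of the theorem of \cite{BKS99}.} Quantitative versions for product measures are given in \cite{KK13,Bou14}. The combination of a martingale decomposition, hypercontractivity and H\"older's inequality used in Section~\ref{sec:diff} is that of van Handel's short proof \cite{Ros20}; see also \cite{CD25}. Here the martingale is the one attached to the dynamics, and we write the decomposition as a differential formula, in the spirit of \cite{TV23}.

\paragraph{Sensitivity to a driving noise.} The Brownian web is sensitive to the arrows that generate it \cite{Tsi04}, and the consensus opinion of the voter model is sensitive to its graphical construction \cite{AABP22}. Crossing events for a Glauber dynamics run for a bounded time from a product measure are considered in \cite{AABT21}. Galicza and Pete \cite{GP24} study Ising measures through their representations as factors of i.i.d.\ variables. To our knowledge, the sensitivity of the critical Ising measure had not been established before.

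\paragraph{Damage and diffusive bounds.} Damage spreading has been studied extensively in physics, see for instance \cite{DW87}. Its relation with static correlations appears in \cite{CAHJ89}. Our diffusive bound is a version of Davies' method of exponential weights \cite{Dav87}. It is close in spirit to the proof by Masaoka, Soejima and Watanabe \cite{MSW25} that the dynamical exponent is at least $2$, which also exploits the fact that the generator is a sum of local projections. The inequality of Section~\ref{sec:kato} is a discrete counterpart of the maximum principle in the Helffer--Sj\"ostrand representation \cite{HS94}.

\section{A differential formula along the dynamics}\label{sec:diff}

This section applies in two settings:
\begin{itemize}
\item[(I)] the Ising model on $\Z^d$ at $\beta\le\beta_c$;
\item[(II)] a measure $\mu$ on $\{-1,+1\}^V$, with $V$ finite, whose one-site conditional probabilities $p_x$ are increasing functions with values in a fixed finite subset of $(0,1)$. The constants then depend only on this subset.
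\end{itemize}
The dynamics and the pair $(\sigma,\sigma^\eps)$ are defined as in Section~\ref{ssec:noise}.

Let $\cD$ be the space of continuous functions $f$ with $\sum_x\|\nabla_xf\|_\infty<\infty$. By \cite[Theorem~I.3.9]{Lig85}, $\cD$ is preserved by $P_t$ and contained in the domain of the generator $L$. In setting (I), a disagreement can only travel along a path of successive rings. Counting these paths gives
\begin{equation}\label{eq:speed}
\|\nabla_yP_tf\|_\infty\le\sum_x(e^{tA})_{yx}\|\nabla_xf\|_\infty ,
\end{equation}
where $A$ is the adjacency matrix of $\Z^d$. This ensures that the sums over sites below converge absolutely, locally uniformly in time. The semigroup preserves increasing functions, and $P_tf\to\mu(f)$ uniformly as $t\to\infty$.

Set $\xi_x=\one_{\sigma_x=+1}-p_x$ and $c_x=p_x(1-p_x)$, so that $c\le c_x\le1/4$. Then
\[
L=\sum_xL_x,\qquad L_xf=-\xi_x\nabla_xf ,
\]
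and $-L_x$ is an orthogonal projection in $L^2(\mu)$. If $v$ does not depend on $\sigma_x$, then
\begin{equation}\label{eq:ibp}
\mu(\xi_x\,v\,f)=\mu(c_x\,v\,\nabla_xf).
\end{equation}
We write $\cE(f,g)=-\mu(fLg)=\sum_x\mu(c_x\nabla_xf\,\nabla_xg)$. For $f,g\in\cD$,
\begin{equation}\label{eq:cov}
\Cov(f,g)=\int_0^\infty\cE(P_tf,g)\,dt,\qquad\Var(f)=2\int_0^\infty\cE(P_tf)\,dt .
\end{equation}

Finally, let $T_\eps$ be the operator, acting on square-integrable functions of the clocks and labels, that averages over the resampling. It is self-adjoint and non-negative. In particular $\COV_\eps(f)\ge0$, and
\begin{equation}\label{eq:CS}
\Cov\big(f(\sigma),g(\sigma^\eps)\big)^2\le\COV_\eps(f)\,\COV_\eps(g).
\end{equation}

\begin{proposition}\label{prop:W}
There exist $c_1\in(0,1)$ and $c,C>0$ such that, for every $f\in\cD$ and $\eps\in(0,1]$,
\[
\COV_\eps(f)\le C\,W(f)^{\theta}\,\Var(f)^{1-\theta},\qquad\text{where }\theta=c_1\eps .
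\]
If $f$ is increasing, then also $\COV_\eps(f)\ge c(1-\eps)W(f)$.
\end{proposition}

The upper bound follows from two lemmas.

\begin{lemma}[Differential inequality]\label{lem:diff}
For every $f\in\cD$ and $t\ge0$,
\[
-\frac{d}{dt}\Qu_\eps(P_tf)\le\sum_x\Qu_\eps\big(|\nabla_xP_tf|\big).
\]
\end{lemma}

\begin{proof}
The two dynamics, driven by the original labels and by the resampled ones, together form a Markov process. The law of $(\sigma,\sigma^\eps)$ is invariant for this process. Let $F=P_tf$, and let $\delta_x$ and $\delta_x'$ be the changes of $F(\sigma)$ and $F(\sigma^\eps)$ caused by one further joint update at $x$. We apply the generator of the pair to the function $(\eta,\eta')\mapsto F(\eta)F(\eta')$. By invariance,
\[
0=\E\big[LF(\sigma)F(\sigma^\eps)\big]+\E\big[F(\sigma)LF(\sigma^\eps)\big]+\sum_x\E[\delta_x\delta_x'].
\]
The first two terms add up to $\frac{d}{dt}\Qu_\eps(P_tf)$. The lemma follows since $|\delta_x|\le|\nabla_xF(\sigma)|$ and $|\delta_x'|\le|\nabla_xF(\sigma^\eps)|$.
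\end{proof}

\begin{lemma}[Hypercontractivity of the pair]\label{lem:hyper}
There exists $c_1\in(0,1)$ such that, with $\theta=c_1\eps$, every bounded function $F\ge0$ satisfies
\[
\Qu_\eps(F)\le\mu(F)^{2\theta}\,\mu(F^2)^{1-\theta}.
\]
\end{lemma}

\begin{proof}
Condition on the clocks. Each single update preserves $\mu$. In a bounded time interval, the updates that can affect a given finite set of spins belong to a finite set determined by the clocks. Starting the dynamics from $\mu$ at time $-t$ and letting $t\to\infty$, we see that the conditional law of $\sigma$ is still $\mu$.

The possible values of the $p_x$ cut $[0,1]$ into finitely many intervals, each of length at least some $\lambda>0$. An update uses only the interval that contains its label. Hence $F(\sigma)$ is a function of countably many i.i.d.\ variables whose atoms all have mass at least $\lambda$.

For such variables, the general hypercontractivity theorem \cite[Chapter~10]{oDo14} states the following. If $b>2$, $1/b+1/b'=1$ and $\rho\le(b-1)^{-1/2}\lambda^{1/2-1/b}$, then the noise operator of correlation $\rho$ is a contraction from $L^{b'}$ to $L^2$. The condition holds for $\rho=\sqrt{1-\eps}$ and $b=2+c\eps$, with $c=c(\lambda)$ small. Therefore
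\[
\E\big[F(\sigma)F(\sigma^\eps)\mid\text{clocks}\big]\le\|F\|_{L^{b'}(\mu)}^2 .
\]
By H\"older's inequality, $\|F\|_{b'}\le\|F\|_1^{\theta}\|F\|_2^{1-\theta}$ for every $0\le\theta\le1-2/b$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:W}]
Since $\Qu_\eps(P_tf)\to\mu(f)^2$, the two lemmas give
\[
\COV_\eps(f)\le\int_0^\infty\sum_x\mu\big(|\nabla_xP_tf|\big)^{2\theta}\,\mu\big((\nabla_xP_tf)^2\big)^{1-\theta}dt .
\]
The upper bound follows from H\"older's inequality in $(x,t)$ and \eqref{eq:cov}.

For the lower bound, let $a(x,t)$ be bounded and compactly supported, with $\sum_x\int_0^\infty a(x,t)^2dt=1$. Define
\[
Y=\sum a(x,t)\,\sqrt{12}\,\big(\tfrac12-U\big),
\]
where the sum runs over the rings $(x,-t)$ with $t>0$, and $U$ is the label of the ring. Then $\E[Y]=0$, $\E[Y^2]=1$ and $T_\eps Y=(1-\eps)Y$. Since $T_\eps$ is self-adjoint and non-negative,
\[
\COV_\eps(f)\ge(1-\eps)\,\E[f(\sigma)Y]^2 .
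\]
We compute the last expectation with the Mecke formula, by adding a ring at $(x,-t)$. Just before this ring, the configuration has law $\mu$ and is independent of the later updates. Since $\int_0^p\sqrt{12}(\frac12-u)\,du=\sqrt3\,p(1-p)$, we get
\[
\E[f(\sigma)Y]=\sqrt3\sum_x\int_0^\infty a(x,t)\,\mu(c_x\nabla_xP_tf)\,dt .
\]
If $f$ is increasing, then $\mu(c_x\nabla_xP_tf)\ge c\,\mu(|\nabla_xP_tf|)$. Optimizing over $a$ ends the proof.
\end{proof}

For increasing functions, $W$ lies between two static quantities.

\begin{lemma}\label{lem:static}
For every increasing $f\in\cD$,
\[
c\,H(f)\le W(f)\le C\sum_x\Cov(f,\sigma_x)^2 .
\]
\end{lemma}

\begin{proof}
Let $u_x(t)=\mu(\nabla_xP_tf)$. We claim that
\begin{equation}\label{eq:harnack}
u_x(t+s)\ge c\,u_x(t)\qquad\text{for all }t\ge0\text{ and }s\in[0,1].
\end{equation}
Let $F=P_tf$ and $\mu_x^-=\mu(\,\cdot\mid\sigma_x=-1)$. Sample $\eta\sim\mu_x^-$, and run two copies $X^-\le X^+$ of the dynamics from $\eta$ and $\eta^{x,+}$. With probability $e^{-s}$, the clock at $x$ does not ring before time $s$. Given this event, $X_s^-$ has law $\mu_x^-$ and $X_s^+\ge(X_s^-)^{x,+}$. Since $F$ is increasing,
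\[
\mu_x^-(\nabla_xP_sF)\ge e^{-s}\mu_x^-(\nabla_xF).
\]
This proves \eqref{eq:harnack}, because $\mu_x^-(v)\asymp\mu(v)$ for non-negative $v$ not depending on $\sigma_x$.

The lower bound on $W(f)$ follows from \eqref{eq:harnack} with $t=0$. The claim also gives $\sup_tu_x(t)\le C\int_0^\infty u_x$, hence $\int_0^\infty u_x^2\le C(\int_0^\infty u_x)^2$. Finally, $\int_0^\infty u_x\asymp\Cov(f,\sigma_x)$ by \eqref{eq:cov}.
\end{proof}

\begin{remark}
If $\beta<\beta_c$, the susceptibility is finite and $\Var(M_n)\le CH(M_n)$. The lower bounds above then give $\COV_\eps(M_n)\ge c(1-\eps)\Var(M_n)$. So the magnetization is not noise sensitive at any $\beta<\beta_c$.
\end{remark}

\section{A comparison inequality for non-monotone functions}\label{sec:kato}

From now until the end of Section~\ref{sec:app}, we work in setting (I). Reversibility gives $\cE(P_tf,G)=\cE(f,P_tG)$. The next proposition shows that one inequality survives when the gradients of $P_tf$ and $f$ are replaced by their absolute values.

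\begin{proposition}\label{prop:kato}
Let $f,G\in\cD$, with $G$ increasing. For every $t\ge0$,
\[
\sum_x\mu\big(c_x\,|\nabla_xP_tf|\,\nabla_xG\big)\le\sum_x\mu\big(c_x\,|\nabla_xf|\,\nabla_xP_tG\big).
\]
\end{proposition}

\begin{proof}
For $s\in[0,t]$, let $u=P_sf$ and $g=P_{t-s}G$, and set
\[
\Psi(s)=\sum_x\mu\big(c_x|\nabla_xu|\,\nabla_xg\big).
\]
The function $\Psi$ is Lipschitz, so it suffices to show that $\Psi'\le0$ almost everywhere. Let $\tau_x\in\{-1,0,1\}$ be the sign of $\nabla_xu$. It does not depend on $\sigma_x$. For almost every $s$,
\[
\Psi'(s)=\sum_x\mu\big(c_x\tau_x\nabla_xg\,\nabla_xLu\big)-\sum_y\mu\big(c_y|\nabla_yu|\,\nabla_yLg\big).
\]
Using \eqref{eq:ibp} and the formula for $L$, we rewrite this as
\begin{equation}\label{eq:Psi}
\Psi'(s)=\sum_{x,y}\mu\Big(\xi_x\xi_y\,\nabla_xg\,\big(|\nabla_yu|-\tau_x\nabla_yu\big)\Big).
\end{equation}
The terms with $x=y$ vanish. Fix $x\ne y$, and condition on all the other spins. We show that the terms $(x,y)$ and $(y,x)$ have a non-positive sum.

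The four values of $(\sigma_x,\sigma_y)$ are the corners of a square. Let $m_i$ be the conditional probability of the corner $i$. Orient the four sides from $-$ to $+$, and view $\nabla g$, $\nabla u$ and $\tau$ as functions on the sides. The contribution of the pair $\{x,y\}$ to \eqref{eq:Psi} is
\begin{equation}\label{eq:B}
B(\nabla g,|\nabla u|)-B(\tau\nabla g,\nabla u),
\end{equation}
where $B$ is the symmetric bilinear form with the following entries. Put $k_i=m_i|\xi_x(i)\xi_y(i)|$. If two distinct sides $e,e'$ meet at the corner $i$, then
\[
B_{ee'}=k_i\ \text{ for }i\in\{++,--\},\qquad B_{ee'}=-k_i\ \text{ for }i\in\{+-,-+\}.
\]
All the other entries are zero.

By detailed balance, $m_i|\xi_y(i)|$ takes the same value at $++$ and at $+-$. At these two corners $|\xi_x|=1-p_x$, and $p_x$ is increasing, so $k_{++}\le k_{+-}$. In the same way $k_{--}\le k_{-+}$. Exchanging $x$ and $y$ gives $k_{++}\le k_{-+}$ and $k_{--}\le k_{+-}$. We can thus choose $\kappa$ with
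\[
\max(k_{++},k_{--})\le\kappa\le\min(k_{+-},k_{-+}).
\]

For a function $v$ on the sides, let $\curl(v)$ be its sum along the path from $--$ to $++$ through $+-$, minus its sum along the path through $-+$. Define
\[
\widetilde B(v,v')=B(v,v')+\kappa\,\curl(v)\,\curl(v').
\]
Gradients have zero curl, so \eqref{eq:B} is unchanged when $B$ is replaced by $\widetilde B$. The off-diagonal entries of $\widetilde B$ are $k_i-\kappa$ for sides meeting at $i\in\{++,--\}$, $\kappa-k_i$ for sides meeting at $i\in\{+-,-+\}$, and $-\kappa$ for opposite sides. They are all non-positive. Now \eqref{eq:B} equals
\[
\sum_{e,e'}\widetilde B_{ee'}\,(\nabla g)_e\,\big(|\nabla u|_{e'}-\tau_e(\nabla u)_{e'}\big).
\]
The diagonal terms vanish, and the others are non-positive because $\nabla g\ge0$.
\end{proof}

\section{Decay of the damage}\label{sec:decay}

It is convenient to work with
\[
r(t)=\sum_x\cE(P_t\sigma_0,\sigma_x),
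\]
a sum of non-negative terms. By reversibility, $r(t)=2\sum_x\mu(c_0\nabla_0P_t\sigma_x)$. By monotonicity, $D(t)=\frac12\sum_x\mu(\nabla_0P_t\sigma_x)$. Hence $r(t)\asymp D(t)$. The following estimate is the heart of the paper.

\begin{proposition}[Decay of the damage]\label{prop:decay}
The function $r$ is non-increasing. Moreover, there exists $C>0$ such that, for every $n\ge1$ and $1\le T\le n^2$,
\[
r(T)\le\frac{\chi(3n)}{T}+Ce^{-n/\sqrt T}.
\]
\end{proposition}

\begin{proof}
We first prove a weighted energy estimate, then use it to confine the damage to a box, and finally compare the confined damage with the two-point function.

\medskip
\noindent\textbf{Step 1: A weighted differential inequality.}

\smallskip
\noindent Let $\alpha\in(0,1]$, and let $h:\Z^d\to\R_+$ be bounded, with $|h(x)-h(y)|\le1$ whenever $x\sim y$. Put $w_x=e^{\alpha h(x)}$. For a local function $f$, define
\[
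S(t)=\sum_xw_x^2\,\|L_xP_tf\|_2^2 .
\]
We claim that
\begin{equation}\label{eq:davies}
S'(t)\le4d\,\alpha^2S(t).
\end{equation}
Let $F=P_tf$ and $K_{xy}=\mu(L_xF\,L_yF)$. Since $-L_x$ is an orthogonal projection, $\frac{d}{dt}\|L_xF\|_2^2=-2\sum_yK_{xy}$. Therefore
\[
S'(t)=-\sum_{x,y}(w_x^2+w_y^2)K_{xy}=-2\Big\|\sum_xw_xL_xF\Big\|_2^2-\sum_{x,y}(w_x-w_y)^2K_{xy}.
\]
If $x$ and $y$ are distinct and not adjacent, then $L_x$ and $L_y$ commute, so $K_{xy}=\|L_xL_yF\|_2^2\ge0$. If $x\sim y$, then $(w_x-w_y)^2\le2\alpha^2w_xw_y$. Summing over ordered pairs of neighbours,
\[
S'(t)\le2\alpha^2\sum_{x\sim y}w_xw_y\|L_xF\|_2\|L_yF\|_2\le4d\,\alpha^2S(t).
\]

\medskip
\noindent\textbf{Step 2: The damage spreads at most diffusively.}

\smallskip
\noindent Let $1\le T\le n^2$ and $t\le T$. Take $f=M_n$ and $\alpha=1/\sqrt T$, and let $h$ be the $\ell^\infty$ distance to $\Lambda_n$. Then $S(0)\le|\Lambda_n|$. Applying \eqref{eq:davies} to $\min(h,R)$ and letting $R\to\infty$, we obtain $S(t)\le C|\Lambda_n|$.

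By translation invariance,
\[
|\Lambda_n|\,r(t)=\cE(P_tM_n,M_{2n})+\sum_{x\notin\Lambda_{2n}}\cE(P_tM_n,\sigma_x).
\]
Each term of the last sum lies between $0$ and $\|L_xP_tM_n\|_2$. Since $\alpha\ge1/n$,
\[
\sum_{x\notin\Lambda_{2n}}w_x^{-2}\le Ce^{-2\alpha n}\sum_{j\ge1}(n+j)^{d-1}e^{-2j/n}\le C|\Lambda_n|e^{-2\alpha n}.
\]
The Cauchy--Schwarz inequality now gives, for all $t\le T$,
\begin{equation}\label{eq:confine}
0\le r(t)-\frac{\cE(P_tM_n,M_{2n})}{|\Lambda_n|}\le Ce^{-n/\sqrt T}.
\end{equation}

\medskip
\noindent\textbf{Step 3: Integration in time.}

\smallskip
\noindent The series defining $r(t)$ converges, so $r(t)=\lim_{m\to\infty}\cE(P_tM_m,M_m)/|\Lambda_m|$. Each of these ratios is non-increasing in $t$ by the spectral theorem, and so is $r$. Next,
\[
\int_0^T\cE(P_tM_n,M_{2n})\,dt=\mu(M_nM_{2n})-\mu\big((P_TM_n)\,M_{2n}\big)\le|\Lambda_n|\,\chi(3n).
\]
Indeed, $P_TM_n$ and $M_{2n}$ are increasing and centred, so the subtracted term is non-negative by the FKG inequality. We conclude from $r(T)\le\frac1T\int_0^Tr(t)\,dt$ and \eqref{eq:confine}.
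\end{proof}

\begin{corollary}\label{cor:decay}
If \eqref{eq:anom} holds, then $D(t)\to0$. If $d=2$ and $\beta=\beta_c$, then for $t\ge2$,
\[
D(t)\le C\,t^{-1/8}(\log t)^{7/4}.
\]
\end{corollary}

\begin{proof}
Fix $K\ge1$ and take $T=n^2/K^2$. Letting $n\to\infty$ along a sequence on which $\chi(3n)/n^2\to0$, we get $\inf r\le Ce^{-K}$. Since $K$ is arbitrary, the first statement follows. For the second one, take $T=t$ large and $n=\lceil\sqrt t\log t\rceil$, and use \eqref{eq:wu}.
\end{proof}

\section{Noise sensitivity for general functions}\label{sec:main}

\begin{proposition}\label{prop:split}
For every local function $f$ and every $T>0$,
\[
W(f)\le C\min\big(e^{4dT}H(f),\ T\,\cE(f)\big)+C\,r(T)\Var(f).
\]
\end{proposition}

\begin{proof}
Let $(a_x)$ be non-negative and finitely supported, with $\sum_xa_x^2=1$, and let $G=\sum_xa_x\sigma_x$. By Proposition~\ref{prop:kato}, for every $F\in\cD$ and $s\ge0$,
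\begin{equation}\label{eq:dual}
\sum_xa_x\,\mu(|\nabla_xP_sF|)\le C\sum_x\mu\big(c_x|\nabla_xF|\,\nabla_xP_sG\big).
\end{equation}
The supremum of the left-hand side over $(a_x)$ is $H(P_sF)^{1/2}$. We bound the right-hand side in two ways.

First, the matrix $A$ has norm $2d$ on $\ell^2$. So \eqref{eq:speed} gives $\sum_x\|\nabla_xP_sG\|_\infty^2\le4e^{4ds}$, and \eqref{eq:dual} gives $H(P_sf)\le Ce^{4ds}H(f)$. We also have $H(P_sf)\le C\cE(P_sf)\le C\cE(f)$ by Jensen's inequality. These two bounds control the integral \eqref{eq:W} over $[0,T]$.

Second, the right-hand side of \eqref{eq:dual} with $s=T$ is at most $C\,\cE(F)^{1/2}\cE(P_TG)^{1/2}$. Moreover,
\[
\cE(P_TG)=\sum_{x,y}a_xa_y\,\cE(P_{2T}\sigma_x,\sigma_y)\le r(2T)\le r(T),
\]
because the matrix in this sum is symmetric, has non-negative entries, and has row sums $r(2T)$. This proves \eqref{eq:sketch}. Taking $F=P_tf$ and using \eqref{eq:cov},
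\[
\int_T^\infty H(P_tf)\,dt\le C\,r(T)\int_0^\infty\cE(P_tf)\,dt\le C\,r(T)\Var(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
The last statement follows from the equivalence and Corollary~\ref{cor:decay}.

\smallskip
\noindent$(3)\Rightarrow(1)$. Let $(f_n)$ be as in (1). By Proposition~\ref{prop:split}, for every $T>0$,
\[
\limsup_{n\to\infty}W(f_n)\le C\,r(T)\sup_n\Var(f_n).
\]
Hence $W(f_n)\to0$, and Proposition~\ref{prop:W} shows that $(f_n)$ is noise sensitive.

\smallskip
\noindent$(1)\Rightarrow(2)$. We have $H(M_n)=4|\Lambda_n|$, while $\Var(M_n)/|\Lambda_n|\to\infty$ because $\chi(n)\to\infty$.

\smallskip
\noindent$(2)\Rightarrow(3)$. Assume that $r_\infty=\inf r>0$. Choose $\delta\in(0,1)$ so small that, for $T=\delta n^2$, the right-hand side of \eqref{eq:confine} is at most $r_\infty/2$. For $n$ large and all $t\le T$, we then have
\[
\sum_{x\in\Lambda_{2n}}\mu(\nabla_xP_tM_n)\ge\cE(P_tM_n,M_{2n})\ge\tfrac12r_\infty|\Lambda_n|.
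\]
By the Cauchy--Schwarz inequality, $H(P_tM_n)\ge c\,r_\infty^2n^d$ for these $t$. Hence $W(M_n)\ge c\,\delta\,r_\infty^2n^{d+2}$. On the other hand, $\Var(M_n)\le|\Lambda_n|\chi(2n)\le Cn^{d+2}$. The lower bound of Proposition~\ref{prop:W} gives
\[
\COV_\eps(M_n)\ge c(1-\eps)\,\delta\,r_\infty^2\Var(M_n),
\]
so (2) fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BKS}]
By \eqref{eq:wu}, condition \eqref{eq:anom} holds in the plane, so the direct implication is Item (1) of Theorem~\ref{thm:crit}. For increasing $f$, Proposition~\ref{prop:W} and Lemma~\ref{lem:static} give $\COV_{1/2}(f)\ge cH(f)$. This is the converse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
We may assume that $\Var(f)=1$. Since $\COV_\eps(f)\le1$, we may also assume that $\cE(f)\le1$. Corollary~\ref{cor:decay} implies that $r(T)\le CT^{-1/9}$ for $T\ge1$. Proposition~\ref{prop:split} with $T=\cE(f)^{-9/10}$ gives $W(f)\le C\cE(f)^{1/10}$, and Proposition~\ref{prop:W} gives the first statement. The second one follows because $\cE(M_n)/\Var(M_n)\le Cn^{-7/4}$ by \eqref{eq:wu}.
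\end{proof}

\section{Applications to crossings and to the magnetization}\label{sec:app}

In this section $d=2$ and $\beta=\beta_c$. By Theorem~\ref{thm:BKS}, Corollary~\ref{cor:ex} amounts to $H(g_n)\to0$ and $H(\Maj_n)\to0$.

\subsection{Crossing events}

We adapt the exploration argument of \cite{BKS99}.

\begin{proof}[Proof of Corollary~\ref{cor:ex} for crossings]
Reveal the spins on the left side of $\Lambda_n$. Then reveal, one at a time and according to a fixed rule, the spins of $\Lambda_n$ adjacent to a revealed $+$ spin, until none is left. This determines $g_n$. Let $J_x$ be the indicator that $x$ is revealed. It does not depend on $\sigma_x$, and it equals $1$ whenever $x$ is pivotal. By \eqref{eq:ibp},
\[
\mu(c_x\nabla_xg_n)=\mu(g_n\,\xi_xJ_x).
\]
Let $x,y$ be distinct and not adjacent. Neither $\xi_x$ nor the event that both sites are revealed, with $x$ before $y$, depends on $\sigma_y$. The same holds with $x$ and $y$ exchanged. Hence $\mu(\xi_xJ_x\,\xi_yJ_y)=0$. It follows that, for any real numbers $(a_x)$,
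\[
\Big(\sum_xa_x\,\mu(c_x\nabla_xg_n)\Big)^2\le\mu\Big(\big(\textstyle\sum_xa_x\xi_xJ_x\big)^2\Big)\le5\displaystyle\sum_xa_x^2\,\mu(J_x).
\]
Optimizing over $(a_x)$ supported in the right half $\{x_1\ge0\}$ of $\Lambda_n$, we find
\[
\sum_{x:\,x_1\ge0}\mu(\nabla_xg_n)^2\le C\max_{x:\,x_1\ge0}\mu(J_x).
\]
If such a site is revealed, one of its neighbours is connected to distance $n-1$ by a path of $+$ spins. There is no infinite $+$ cluster at $\beta_c$ \cite{CNPR76}, so the right-hand side tends to $0$. The left half is treated by symmetry.
\end{proof}

\subsection{Majority and the magnetization field}

Write $N=|\Lambda_n|$, which is odd.

\begin{lemma}\label{lem:anti}
We have $\mu(|M_n|\le2\sqrt N)\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Fix an integer $K\ge2$. Let $\cF$ be generated by the spins with at least one coordinate in $K\Z$. The other sites form cells, which are translates of $B=\{1,\dots,K-1\}^2$ and are independent given $\cF$. Let $V_n$ be the conditional variance of the sum of the spins over the cells contained in $\Lambda_n$. Since $\mu$ is mixing, $V_n/N$ converges in probability to
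\[
v_K=K^{-2}\sum_{x,y\in B}\mu\big(\Cov(\sigma_x,\sigma_y\mid\cF)\big).
\]
The terms of this sum are non-negative by the FKG inequality. By uniqueness of the Gibbs measure, $\mu(\sigma_x\mid\cF)$ is uniformly small when $x$ is far from the boundary of $B$. Therefore $\liminf_Kv_K\ge\chi(R)$ for every $R$, and so $v_K\to\infty$.

Given $\cF$, the Berry--Esseen theorem applied to the sums over the cells shows that
\[
\mu\big(|M_n|\le2\sqrt N\mid\cF\big)\le C(\sqrt N+K^2)/\sqrt{V_n}.
\]
By bounded convergence, $\limsup_n\mu(|M_n|\le2\sqrt N)\le C/\sqrt{v_K}$. Now let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ex} for majority]
A site $x\in\Lambda_n$ is pivotal exactly when $M_n-\sigma_x=0$. Thus $\mu(\nabla_x\Maj_n)\asymp\mu(M_n=1,\sigma_x=+1)$. These last probabilities are at most $\mu(M_n=1)$, and their sum is at least $\frac N2\mu(M_n=1)$. With $\Xi=\sum_{x\in\Lambda_n}\xi_x$, we deduce from \eqref{eq:ibp} that
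\[
H(\Maj_n)\le\frac CN\Big(\sum_x\mu(\nabla_x\Maj_n)\Big)^2\le\frac CN\,\mu(\Maj_n\,\Xi)^2 .
\]
Let $\psi$ be the truncation of $\frac12+\frac{M_n}{2\sqrt N}$ to $[0,1]$, and let $E=\{|M_n|\le2\sqrt N\}$. Then $|\Maj_n-\psi|\le\one_E$ and $0\le\nabla_x\psi\le N^{-1/2}\one_E$. Also $\mu(\Xi^2)\le CN$, since $\mu(\xi_x\xi_y)=0$ for distinct non-adjacent sites. Hence
\[
\mu(\Maj_n\,\Xi)=\mu\big((\Maj_n-\psi)\,\Xi\big)+\sum_{x\in\Lambda_n}\mu(c_x\nabla_x\psi)\le C\sqrt{N\mu(E)} .
\]
So $H(\Maj_n)\le C\mu(E)$, which tends to $0$ by Lemma~\ref{lem:anti}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:field}]
Fix finitely many test functions. Let $F_n$ and $G_n$ be obtained by applying two fixed bounded Lipschitz functions to the values of $\Phi_n$ on these test functions. Then $F_n$ depends on $O(n^2)$ spins and $|\nabla_xF_n|=O(n^{-15/8})$, so $\cE(F_n)=O(n^{-7/4})$. By Theorem~\ref{thm:slow}, $\COV_{\eps_n}(F_n)=O(n^{-c\eps_n})$, which tends to $0$. By \eqref{eq:CS}, $\Cov(F_n(\sigma),G_n(\sigma^{\eps_n}))\to0$. Each marginal converges by \cite{CGN15}, so the pair converges to the product law.
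\end{proof}

\section{FK percolation on $\Z^2$}\label{sec:FK}

Fix $1<q<2$ and $p=p_c=\sqrt q/(1+\sqrt q)$. Let $\phi^0_G$ and $\phi^1_G$ be the free and wired FK measures on a finite subgraph $G$ of $\Z^2$, and let $\phi$ be the infinite-volume measure. It is unique and has no infinite cluster \cite{DST17}.

Clocks and labels are now attached to the edges. When the clock of $e$ rings with label $U$, the edge becomes open if $U\le p_e$, and closed otherwise. Here $p_e=p$ if the endpoints of $e$ are connected without using $e$, and $p_e=p/(p+q(1-p))$ if they are not. On $\Lambda_N$ with free boundary conditions, we are in setting (II) of Section~\ref{sec:diff}, with constants independent of $N$. The resulting configurations $\omega^N$ increase with $N$, and their limit $\omega$ has law $\phi$ \cite{HJL02}. We define $\omega^\eps$ and $\COV_\eps$ by resampling the labels, as before.

For an edge $e$ at the origin, let $\Delta(R)=\phi^1_{\Lambda_R}(\omega_e)-\phi^0_{\Lambda_R}(\omega_e)$. We use the two following results \cite[Theorem~1.1 and Corollary~1.2]{Pei26}. They are deduced there from the scaling relations of \cite{DM22} and from the convergence of the interfaces to a conformal loop ensemble (see \cite{Ope26}).
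\begin{itemize}
\item[\textbf{(F1)}] $\Delta(R)=R^{-\iota+o(1)}$, where $\iota=\frac{3\kappa}8-1$ and $\kappa=4\pi/\arccos(-\sqrt q/2)$. In particular $\iota>1$.
\item[\textbf{(F2)}] The second derivative of the free energy in the edge parameter stays bounded near $p_c$.
\end{itemize}
By (F2), the density of open edges is Lipschitz near $p_c$. By monotonicity, raising the parameter on a finite set of edges increases the probability that $e$ is open by no more than raising it everywhere. Differentiating at $p_c$, and letting the finite set grow, we obtain
\begin{equation}\label{eq:heat}
\sum_{e'}\Cov_\phi(\omega_e,\omega_{e'})<\infty .
\end{equation}

\begin{lemma}\label{lem:FK}
For every increasing local function $f$ with values in $[0,1]$,
\[
\COV_\eps(f)\le C\Big(\sum_e\Cov_\phi(f,\omega_e)^2\Big)^{c_1\eps}.
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:W} and Lemma~\ref{lem:static}, the inequality holds for $\phi^0_{\Lambda_N}$, uniformly in $N$. As $N\to\infty$, the left-hand side and each covariance converge. It remains to dominate the sum.

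Suppose that $f$ depends only on the edges of $\Lambda_m$. Let $e$ be an edge of $\Lambda_N$ that lies in $\Lambda_{m+R+1}$ but not in $\Lambda_{m+R}$, where $R\ge1$. Given $\omega_e$, the configuration in $\Lambda_{m+R}$ lies stochastically between the free and wired measures of this box. An increasing coupling of these two measures gives
\[
0\le\Cov_{\phi^0_{\Lambda_N}}(f,\omega_e)\le\phi^1_{\Lambda_{m+R}}(f)-\phi^0_{\Lambda_{m+R}}(f)\le Cm^2\Delta(R).
\]
By (F1), $\sum_R(m+R)\Delta(R)^2<\infty$, so dominated convergence applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Let $g_n$ now be the indicator of an open left-right crossing of $\Lambda_n$. By Lemma~\ref{lem:FK} and symmetry, it suffices to prove that
\[
\sum_{e\in\mathcal R}\Cov_\phi(g_n,\omega_e)^2\longrightarrow0,
\]
where $\mathcal R$ is the set of edges of the half-plane $\{x_1\ge0\}$.

Explore, inside $\Lambda_n$, the clusters of the left side. Let $\cF$ be the $\sigma$-algebra of this exploration, and let $Z_e=\phi(\omega_e\mid\cF)$. Given $\cF$, the configuration has law $\phi$ conditioned on the states of finitely many edges, so it is positively associated. By the law of total covariance,
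\begin{equation}\label{eq:Z}
\Cov(Z_e,Z_{e'})\le\Cov(\omega_e,\omega_{e'}).
\end{equation}

Let $e\in\mathcal R$ and fix $R\ge1$. If the exploration avoids the box of radius $R$ around an endpoint of $e$, then $|Z_e-\phi(\omega_e)|\le\Delta(R)$. If it does not, then an open path joins the box of radius $R+1$ to distance $n$ from this endpoint. The probability of this event tends to $0$ as $n\to\infty$, uniformly in $e$. Letting $R\to\infty$ afterwards, we get
\[
\delta_n:=\sup_{e\in\mathcal R}\Var(Z_e)\longrightarrow0 .
\]

Let $(a_e)$ be non-negative and finitely supported in $\mathcal R$, with $\sum_ea_e^2=1$. The function $g_n$ is $\cF$-measurable, so \eqref{eq:Z} gives
\begin{align*}
\Big(\sum_ea_e\Cov(g_n,\omega_e)\Big)^2\le\Var\Big(\sum_ea_eZ_e\Big)
&\le\sum_{e,e'}a_ea_{e'}\min\big(\delta_n,\Cov(\omega_e,\omega_{e'})\big)\\
&\le\sum_{e'}\min\big(\delta_n,\Cov(\omega_{e_0},\omega_{e'})\big),
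\end{align*}
where $e_0$ is any fixed edge. The last sum tends to $0$ by \eqref{eq:heat} and dominated convergence. Taking the supremum over $(a_e)$ completes the proof.
\end{proof}

\end{document}
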